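# KAM tori of presymplectic maps under an optimal arithmetic condition

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove an a posteriori KAM theorem for analytic maps preserving a closed 2-form, and we determine the frequencies for which it holds. The form need not be exact or of constant rank, and its kernel need not have compact leaves. The arithmetic condition asks that a small ball survive the removal of caps prescribed by the small divisors. It is the Bruno condition for one frequency and is strictly weaker for two or more. It is also necessary: it is equivalent to the convergence of the Lindstedt series for all analytic potentials in the standard family of exact symplectic maps.

## 1. Introduction

Closed 2-forms with a kernel are the invariant structures of constrained and of quasi-periodically forced Hamiltonian systems. Given such a form $\Omega$ on $M$ and a family of maps with $f_\lambda^*\Omega=\Omega$, one looks for $\lambda$ and $K:\mathbb T^m\to M$ such that
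$$f_\lambda(K(\theta))=K(\theta+\omega).\tag{1.1}$$
Alishah and de la Llave [AL] gave an a posteriori theorem for this equation: close to a non-degenerate approximate solution there is a true one. They assume that $\omega$ is Diophantine and that $\Omega$ is an exact form on $T^*\mathbb T^d\times\mathbb T^n$ whose kernel is the last factor. They leave the non-exact case open. Bauer and Petrov [BP] treat vector fields, again for exact forms and Diophantine frequencies.

We remove these hypotheses on $\Omega$, and we replace the Diophantine condition by one that is necessary and sufficient. Let $\mathbb T^m=\mathbb R^m/2\pi\mathbb Z^m$, and put
$$d_k=|e^{ik\cdot\omega}-1|,\qquad Z_n=\{k\in\mathbb Z^m\setminus\{0\}:d_k\le e^{-2^n}\},\qquad Q_n=\min_{k\in Z_n}|k|.$$
Throughout, $\omega$ is non-resonant, that is, $d_k>0$ for $k\neq0$. The Bruno condition reads $\sum 2^n/Q_n<\infty$.

Start at stage $n$ with a closed ball in $\mathbb R^m$. At each stage $j\ge n$ remove from the current convex set, for all $k\in Z_j$, the cap of depth $2^j/|k|$ in the direction $k$. We call $\omega$ a *convex Bruno vector* if every ball survives, provided that the process starts late enough. Our results can be summarized as follows.

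**Theorem 1.1.** *Let $\omega$ be a convex Bruno vector and let $f_\lambda$ be a non-degenerate family of analytic maps preserving a closed 2-form. Then near every sufficiently accurate, approximately coisotropic solution of (1.1) there is an analytic solution.*

*If $\omega$ is not a convex Bruno vector, this theorem fails for the exact symplectic maps*
$$f(x,y)=(x+y+\nabla V(x),\ y+\nabla V(x)),\qquad (x,y)\in\mathbb T^m\times\mathbb R^m,\tag{1.2}$$
*and the Lindstedt series diverges for some real analytic $V$.*

*For each $m\ge2$ there are convex Bruno vectors that are not Bruno.*

The precise statements are Theorems 3.2 and 3.5 and Proposition 8.1.

For symplectic systems, the weakest condition known to us under which analytic KAM tori persist is Bruno's; see [Rü2, Ge, BF]. For $m=1$ it is optimal, by work of Yoccoz [Y], Davie [Da] and Bounemoura [Bo]. The closest work in higher dimension is that of Argentieri and Corsi [AC]. They linearize torus diffeomorphisms under a sufficient "weak-Bryuno" condition, and they exhibit a non-Bruno vector satisfying it. The idea of letting the loss of analyticity depend on the direction is theirs. The recent paper [CLGMM] describes the optimal condition for analytic linearization in higher dimension as largely open. We know of no earlier condition that is both necessary and sufficient for a KAM theorem with $m\ge2$.

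Our existence proof uses the automatic reducibility of [LGJV, AL], on tubes over convex sets. As in [Rü2, Pö], we do not solve for the most resonant modes, but make them small by shrinking the domain. For necessity we use the positivity of the Lindstedt coefficients of semi-standard maps, which Davie [Da] exploited for $m=1$; see also [CM]. The new step is to construct, from these coefficients, convex sets that survive the cutting process.

### Examples and comments

On $\mathbb T^4\times\mathbb R$ take $\Omega=dx_1\wedge dy+dx_2\wedge(dx_3+\sqrt2\,dx_4)$. This form is not exact, and its kernel is an irrational foliation. Theorem 3.2 applies to the torus $y=0$ and to the family obtained by composing a presymplectic map close to the translation by $\omega$ with all small translations. For symplectic forms, coisotropic KAM tori go back to Parasyuk and Herman; see [Se].

The necessity statement has limits that should be kept in mind. For $\omega$ not convex Bruno, we prove that a Lindstedt series diverges, and that the real theorem fails with a threshold independent of the domain. We do not construct one real map having no analytic torus of frequency $\omega$. We also do not claim necessity for each fixed form with a kernel. Finally, we have not compared our condition with that of [AC], which concerns a different problem.

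## 2. Preliminaries and motivation

We use Euclidean norms and the associated operator norms. We write $\langle g\rangle$ for the average over $\mathbb T^m$, and $g_\pm(\theta)=g(\theta\pm\omega)$.

A *body* is a nonempty bounded open convex set $G=-G\subset\mathbb R^m$. Its support function is $h_G$, and $B_s$ is the ball of radius $s$. For $g$ holomorphic on
$$U_G=\{\theta\in\mathbb C^m/2\pi\mathbb Z^m:\operatorname{Im}\theta\in G\}$$
we put $\|g\|_G=\sup_{U_G}|g|$. Cubes give the usual strips. Shifting contours gives
$$|\hat g_k|\le e^{-h_G(k)}\|g\|_G,\qquad \|e^{ik\cdot\theta}\|_G=e^{h_G(k)}.\tag{2.1}$$

**Definition 2.1.** Let $\mathfrak b_n(\omega)\in[0,\infty]$ be the infimum of those $\beta$ for which there are seminorms $\beta|\cdot|\ge h_n\ge h_{n+1}\ge\cdots$ on $\mathbb R^m$ with
$$h_{j+1}(k)\le h_j(k)-2^j\qquad(j\ge n,\ k\in Z_j).$$
We say that $\omega$ is **convex Bruno** if $\mathfrak b_n(\omega)\to0$.

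Seminorms are the support functions of symmetric compact convex sets, so this agrees with the description in the introduction. The choice $h_j=\sum_{i\ge j}2^iQ_i^{-1}|\cdot|$ gives the upper bound in
$$2^n/Q_n\le\mathfrak b_n\le\sum_{j\ge n}2^j/Q_j,\tag{2.2}$$
and the lower bound follows from $h_{n+1}\ge0$.

If $n$ is the largest integer with $k\in Z_n$, then $\log(1/d_k)<2^{n+1}\le2\mathfrak b_n|k|$. Hence, for a convex Bruno vector and any $\rho>0$,
$$\Sigma:=\sum_{k\ne0}d_k^{-1}e^{-2\rho|k|}<\infty .$$
Let $\mathcal Rg=\sum_{k\neq0}(1-e^{ik\cdot\omega})^{-1}\hat g_ke^{ik\cdot\theta}$. By (2.1),
$$|\langle S\,\mathcal Rg\rangle|\le\Sigma\,\|S\|_{B_\rho}\|g\|_{B_\rho}.\tag{2.3}$$

Given $Z=-Z\subset\mathbb Z^m\setminus\{0\}$, let $\Pi$ be the projection on the modes in $Z$, and let $\mathcal R'=\mathcal R(1-\Pi)$. Then
$$\mathcal R'g-(\mathcal R'g)_+=\mathcal R'(g-g_+)=g-\langle g\rangle-\Pi g.\tag{2.4}$$

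**Definition 2.2.** A pair of bodies $G\supset G'$ is **$(\Gamma,\tau)$-admissible** for $Z$ if, for all $g$,
$$\|Dg\|_{G'}\le\Gamma\|g\|_G,\qquad\|\mathcal R'g\|_{G'}\le\Gamma\|g\|_G,\qquad\|\Pi g\|_{G'}\le\tau\|g\|_G .$$

**Proposition 2.3.** *Let $h_G-h_{G'}\ge s|\cdot|$, with $0<s\le1$.*

*(i) If $h_G(k)-h_{G'}(k)\ge s|k|+A2^n$ on $Z_n$, the pair is admissible for $Z_n$ with $\Gamma=C_ms^{-m}e^{2^n}$ and $\tau=C_ms^{-m}e^{-A2^n}$.*

*(ii) If $d_k\ge\gamma|k|^{-\sigma}$ for all $k\ne0$, where $\sigma\ge m$, the pair is admissible for $Z=\emptyset$ with $\Gamma=C_{m,\gamma,\sigma}s^{-\sigma}$ and $\tau=0$.*

*Proof.* The bound on $Dg$ is Cauchy's. The rest of (i) follows from (2.1) and $\sum_ke^{-s|k|}\le C_ms^{-m}$.

For (ii) we use Rüssmann's estimate ([Rü1], [AL, Proposition 2.4]): when a strip is narrowed by $s$, the operator $\mathcal R$ has norm at most $C\gamma^{-1}s^{-\sigma}$. Apply it to $g(\cdot+iy)$ for each $y\in G'$. ∎

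We now fix the setting. Let $M=\mathbb T^a\times\mathbb R^{m+r-a}$. Let $\Omega_z(v,w)=v^\top J(z)w$ be a closed 2-form, and let $f_\lambda$ be a family of maps with $\lambda\in\mathbb R^p$, $p\ge0$. For a torus $K$ and a constant real $m\times r$ matrix $E$, put
$$L_K=DK^\top J(K)DK,\qquad\Theta_K=E^\top DK^\top J(K).$$
Fix $\rho,\delta,H>0$ and a body $G\supset B_\rho$. All data are real for real arguments, and we assume the following.

**(H1)** $K_0$ is holomorphic on $U_{G+B_\delta}$, with $|DK_0|\le H$. On the complex $\rho$-neighbourhood $\mathcal B$ of its image, $J$ is holomorphic and $|J|,|DJ|\le H$. For $|\lambda-\lambda_0|<\rho$, the map $f_\lambda$ is holomorphic on $\mathcal B$, and $f_\lambda^*\Omega=\Omega$ on $\mathcal B\cap f_\lambda^{-1}(\mathcal B)$. The family is $C^2$ in $(z,\lambda)$, with first and second derivatives bounded by $H$.

**(H2)** $\langle L_{K_0}\rangle E=0$, and there is a holomorphic $(m+r)\times r$ matrix $N_0$ on $U_{G+B_\delta}$ such that $\Theta_{K_0}N_0=I_r$ and $P_0=(DK_0,N_0)$ is invertible. Moreover $|E|,|N_0|,|P_0^{-1}|\le H$.

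For an invariant torus $L_K$ is constant. Then (H2) implies that every vector $\Omega$-orthogonal to the torus is tangent to it, that is, the torus is coisotropic.

In Sections 2–6, the constants $C,c,\kappa>0$ depend only on $m,r,p,\rho,H,\Sigma$. Given a body $G'$ with $G\subset G'\subset G+B_\delta$, call $(K,\lambda)$ *controlled on $G'$* if
$$\|K-K_0\|_{G'}+\|DK-DK_0\|_{G'}+|\lambda-\lambda_0|\le\kappa .$$
For $\kappa\le\rho/4$ small, we can then define
$$N=N_0(\Theta_KN_0)^{-1},\quad P=(DK,N),\quad F=Df_\lambda(K),\quad\Lambda=P_+^{-1}\partial_\lambda f_\lambda(K),\quad S=(P_+^{-1}FN)_x .$$
The subscripts $x$ and $y$ denote the first $m$ and the last $r$ rows. These matrices, and $P^{-1}$, are bounded by $C$ and lie within $C\kappa$ of their values at $(K_0,\lambda_0)$. Also $\Theta_KN=I_r$.

The entries of $\langle L_K\rangle$ are multiples of periods of the closed form $\Omega$, so they are homotopy invariants. As $L_K$ is antisymmetric, we get
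$$E^\top\langle L_K\rangle=0.\tag{2.5}$$
This identity takes the place of exactness.

The estimates for one Newton step are made in the following situation.

**(S)** We have bodies $G+B_\delta\supset G_0\supset G_1\supset G_2\supset G_3\supset G$. Consecutive pairs are $(\Gamma,\tau)$-admissible for the same set $Z$, with $\tau\le1\le\Gamma$. The pair $(K,\lambda)$ is controlled on $G_0$. The error $e=f_\lambda\circ K-K_+$ has size $\epsilon=\|e\|_{G_0}$, and $\Gamma^3\epsilon\le c$.

We write $\|\cdot\|_i=\|\cdot\|_{G_i}$ and $\mu=\Gamma^2\epsilon+\tau$, and we drop the index $K$.

### 2.1. Coisotropy of approximately invariant tori

**Lemma 2.4.** *Under (S), $\|\Theta_+F-\Theta\|_1\le C\Gamma\epsilon$ and $\|E^\top L\|_2\le C\mu$.*

*Proof.* We have $F\,DK=DK_++De$ and $F^\top J(K_++e)F=J(K)$. Therefore
$$(DK_++De)^\top J(K_++e)F=DK^\top J(K).$$
Since $\|De\|_1\le\Gamma\epsilon$, multiplying on the left by $E^\top$ gives the first bound. Multiplying on the right by $DK$ gives $\|L-L_+\|_1\le C\Gamma\epsilon$.

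By (2.4), $L-\langle L\rangle=\mathcal R'(L-L_+)+\Pi L$, which is at most $C\mu$ on $G_2$. Now use (2.5). ∎

### 2.2. Automatic reducibility

**Lemma 2.5.** *Under (S),*
$$P_+^{-1}FP=\begin{pmatrix}I_m&S\\0&I_r\end{pmatrix}+(\mathcal E_1,\mathcal E_2),\qquad\|\mathcal E_1\|_2\le C\Gamma\epsilon,\quad\|\mathcal E_2\|_2\le C\mu,$$
*where $\mathcal E_1$ has $m$ columns and $\mathcal E_2$ has $r$ columns.*

*Proof.* The first block column gives $\mathcal E_1=P_+^{-1}De$. For the second, write $FN=DK_+S+N_+S'$ and apply $\Theta_+$. This gives $\Theta_+FN=E^\top L_+S+S'$. By Lemma 2.4 and $\Theta N=I_r$, we get $\|S'-I_r\|_2\le C\mu$. ∎

## 3. Main results

Consider the $(m+r)\times(p+r)$ matrix
$$\mathcal A=\begin{pmatrix}\langle\Lambda_x-S\mathcal R\Lambda_y\rangle&\langle S\rangle\\ \langle\Lambda_y\rangle&0\end{pmatrix}.$$

**Definition 3.1.** The pair $(K_0,\lambda_0)$ is **non-degenerate** if one of the following holds at $(K_0,\lambda_0)$.

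**(H3)** $\mathcal A$ has a right inverse of norm at most $H$.

**(H3′)** On $\mathcal B$ we have $\Omega=d\alpha$ with $\alpha$ holomorphic, each $f_\lambda^*\alpha-\alpha$ is exact where defined, and the first block row of $\mathcal A$ has a right inverse of norm at most $H$.

By (2.3), after decreasing $\kappa$, the same condition holds at every controlled pair, with $2H$ in place of $H$.

**Theorem 3.2.** *Let $\omega$ be convex Bruno. Assume (H1), (H2), and either (H3) or (H3′). Put $\epsilon_0=\|f_{\lambda_0}\circ K_0-(K_0)_+\|_{G+B_\delta}$. There is $n_*$, depending only on $m,r,p,\rho,H,\Sigma$, with the following property. If $n\ge n_*$ and*
$$84\,\mathfrak b_n(\omega)+12\cdot2^{-n}<\delta,\qquad\epsilon_0\le e^{-20\cdot2^n},\tag{3.1}$$
*then (1.1) has a real analytic solution $(K_\infty,\lambda_\infty)$ on $U_G$, with $K_\infty$ an immersion and*
$$\|K_\infty-K_0\|_G+\|DK_\infty-DK_0\|_G+|\lambda_\infty-\lambda_0|\le e^{7\cdot2^n}\epsilon_0 .$$

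*If $d_k\ge\gamma|k|^{-\sigma}$ and $\delta\le1$, it suffices instead that $\epsilon_0\le c'\delta^{4\sigma}$. In that case $\|K_\infty-K_0\|_G+|\lambda_\infty-\lambda_0|\le C'\delta^{-2\sigma}\epsilon_0$, where $c',C'$ also depend on $\gamma,\sigma$.*

For every $\delta>0$, the first inequality in (3.1) holds for all large $n$. No constant depends on $G$. The proof occupies Sections 4–6.

**Remark 3.3.** In the setting and notation of [AL], we have $m=d+n$, $r=d$ and $\langle L\rangle=0$. Take for $E$ the first $d$ columns of the identity, and $N_0=J^{-1}Y$. Then $P_0$ is their frame, with its columns reordered.

They use $p=2d+n$ parameters, and (H3) holds when the first block column of $\mathcal A$ is invertible. Under (H3′), $n$ parameters can suffice, as suggested in [AL, Remark 4.7]. For exact symplectic maps with $\langle S\rangle$ invertible, no parameter is needed.

**Remark 3.4.** The term $\langle S\mathcal R\Lambda_y\rangle$ vanishes when $S$ or $\Lambda_y$ is constant. It is absent from [AL, Definition 3.3], but it cannot be omitted in general.

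To see this, work on $\mathbb T\times\mathbb R$. Let $w=2+\cos x$ and $S=w_+-w$. Let $\psi$ be the time-one map of the Hamiltonian $w(x)y^2/2$, and let $\chi(x,y)=(x,y+\lambda_1S(x))$. Define $f_\lambda$ as the conjugate by $\chi\circ\psi$ of the translation by $(\omega+\epsilon,\lambda_2)$.

The circle $K_0=(\theta,0)$ has error $\epsilon$ at $\lambda=0$. As $\epsilon\to0$, the matrix $\langle\Lambda\rangle$ tends to the invertible matrix $\left(\begin{smallmatrix}-\langle S^2\rangle&2\\0&1\end{smallmatrix}\right)$. Yet for small $\epsilon\neq0$ no $f_\lambda$ has an invariant circle of frequency $\omega$ near $K_0$.

### 3.1. Optimality

A torus $K=(\theta+u,\ \omega+u-u_-)$ is invariant under (1.2) exactly when
$$u_+-2u+u_-=\nabla V(\theta+u).\tag{3.2}$$

**Theorem 3.5.** *For non-resonant $\omega\in\mathbb R^m$, the following are equivalent.*

*(a) $\omega$ is convex Bruno.*

*(b) For every $\delta>0$ there is $\epsilon>0$ such that, for every body $G$ and every real analytic $V$ with $\|V\|_{G+B_\delta}\le\epsilon$, equation (3.2) has a real analytic solution with $\langle u\rangle=0$ and $\|u\|_G\le\delta/2$.*

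*(c) For every real analytic $V$ on $\mathbb T^m$, the Lindstedt series converges. That is, there is a holomorphic map $t\mapsto u_t$ from a disc around $0$ to $C^0(\mathbb T^m,\mathbb C^m)$ such that $u_0=0$, $\langle u_t\rangle=0$, and $u_t$ solves (3.2) for the potential $tV$.*

Statement (b) is a special case of the conclusion of Theorem 3.2. So that conclusion holds for no further frequency. The proof is in Section 7.

### 3.2. A vanishing lemma

The following lemma is the approximate form of the usual flux argument; compare [LGJV] and [AL, Lemma 3.8]. Put $\eta=P_+^{-1}e$.

**Lemma 3.6.** *Under (S) and (H3′), $|\langle\eta_y\rangle|\le C\mu\epsilon$ and $|\langle\Lambda_y\rangle|\le C\mu$.*

*Proof.* Write $\alpha=A(z)\cdot dz$ and $I(K)=\langle DK^\top A(K)\rangle$. Integration by parts gives, along any path of tori,
$$\tfrac d{dt}I(K_t)=-\langle DK_t^\top J(K_t)\dot K_t\rangle .$$
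By exactness, $I(f_\lambda\circ K)=I(K)=I(K_+)$ for all nearby $\lambda$.

Integrating along $K_t=K_++te$ gives $|\langle\Theta_+e\rangle|\le C\Gamma\epsilon^2$. Differentiating $I(f_\lambda\circ K)$ in $\lambda$ gives $|\langle\Theta_+\partial_\lambda f_\lambda(K)\rangle|\le C\Gamma\epsilon$. Finally,
$$\Theta_+e=E^\top L_+\eta_x+\eta_y,\qquad\Theta_+\partial_\lambda f_\lambda(K)=E^\top L_+\Lambda_x+\Lambda_y,$$
and Lemma 2.4 concludes the proof. ∎

## 4. Estimates for the linearized equation

**Proposition 4.1.** *Under (S) and either (H3) or (H3′), there are $\Delta$ and $\zeta\in\mathbb R^p$ with*
$$|\zeta|\le C\epsilon,\qquad\|\Delta\|_2\le C\Gamma^2\epsilon,\qquad\|D\Delta\|_3\le C\Gamma^3\epsilon,$$
$$\|e+F\Delta-\Delta_++\partial_\lambda f_\lambda(K)\zeta\|_2\le C(\Gamma^3\epsilon+\Gamma\tau)\epsilon .\tag{4.1}$$

*Proof.* Use the right inverse to choose $(\zeta,b)\in\mathbb R^p\times\mathbb R^r$ with
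$$\mathcal A\binom{\zeta}{b}=-\binom{\langle\eta_x-S\mathcal R\eta_y\rangle}{\langle\eta_y\rangle}.$$
Under (H3′), solve only the first block row. By (2.3), $|\zeta|+|b|\le C\epsilon$. Define
$$g=\eta+\Lambda\zeta,\qquad\xi_y=b-\mathcal R'g_y,\qquad w=g_x+S\xi_y,\qquad\xi_x=-\mathcal R'w,\qquad\Delta=P\xi .$$
Then
$$\|g\|_0\le C\epsilon,\qquad\|\xi_y\|_1+\|w\|_1\le C\Gamma\epsilon,\qquad\|\xi_x\|_2\le C\Gamma^2\epsilon .$$
The bounds on $\Delta$ and $D\Delta$ follow.

By Lemma 2.5 and (2.4), the expression in (4.1), multiplied by $P_+^{-1}$, equals
$$\mathcal E_1\xi_x+\mathcal E_2\xi_y+\binom{\langle w\rangle+\Pi w}{\langle g_y\rangle+\Pi g_y}.$$
We bound the terms on $G_2$.

- The first two are at most $C(\Gamma^3\epsilon^2+\mu\Gamma\epsilon)$.
- The terms containing $\Pi$ are at most $C\tau\Gamma\epsilon$.
- The first block row gives $\langle w\rangle=\langle S\mathcal R\Pi g_y\rangle$. This is at most $C\tau\epsilon$, by (2.3) and $G_1\supset B_\rho$.
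- The average $\langle g_y\rangle$ vanishes under (H3). Under (H3′) it is at most $C\mu\epsilon$, by Lemma 3.6.

Adding these bounds gives (4.1). ∎

## 5. Estimates for the improved step

**Lemma 5.1.** *In Proposition 4.1, the error $e'$ of $(K+\Delta,\lambda+\zeta)$ satisfies*
$$\|e'\|_3\le C(\Gamma^4\epsilon+\Gamma\tau)\,\epsilon .\tag{5.1}$$

*Proof.* For $c$ small, the segment from $(K(\theta),\lambda)$ to $(K(\theta)+\Delta(\theta),\lambda+\zeta)$ lies in the domain of the family. By Taylor's formula, $e'$ differs from the expression in (4.1) by at most $C(\|\Delta\|_2+|\zeta|)^2\le C\Gamma^4\epsilon^2$. ∎

The composition with $f_\lambda$ is estimated pointwise in $\theta$, and the real translation by $\omega$ preserves every tube. This is why the shape of the bodies does not enter the constants.

## 6. Iteration of the Newton method and convergence

*Proof of Theorem 3.2.* Let $n$ satisfy (3.1). Choose seminorms $h_j$, $j\ge n$, as in Definition 2.1, with $84h_n+12\cdot2^{-n}|\cdot|\le\delta|\cdot|$. For $j\ge n$ and $0\le i\le6$, let $G_{j,i}$ be the body with support function
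$$h_G+14\big((6-i)h_j+ih_{j+1}\big)+(12-i)2^{-j}|\cdot| .$$
These bodies lie between $G$ and $G+B_\delta$, and $G_{j,6}=G_{j+1,0}$. Consecutive support functions differ by $14(h_j-h_{j+1})+2^{-j}|\cdot|$.

Put $T_j=e^{2^j}$. If $n_*$ is large, Proposition 2.3(i) shows that each pair $G_{j,i}\supset G_{j,i+1}$ is admissible for $Z_j$ with
$$\Gamma=T_j^2,\qquad\tau=T_j^{-13}.$$

At level $j$ we make two Newton steps. The first uses $G_{j,0},\dots,G_{j,3}$ and the second uses $G_{j,3},\dots,G_{j,6}$. If the current pair is controlled and its error is at most $T_j^{-20}$, then (S) holds. By (5.1), the step multiplies the error by at most
$$C(T_j^{-12}+T_j^{-11})\le T_j^{-10}.$$

Since $T_{j+1}=T_j^2$, induction shows that the error at the start of level $j$ is at most $(T_n/T_j)^{20}\epsilon_0\le T_j^{-20}$. By Proposition 4.1, the corrections to $K$, $DK$ and $\lambda$ made up to any moment total at most
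$$C\sum_{j\ge n}T_j^6(T_n/T_j)^{20}\epsilon_0\le T_n^7\epsilon_0\le T_n^{-13}\le\kappa .$$
Thus every iterate is controlled, which closes the induction. The iterates converge on $U_G$ to a solution of (1.1) with the stated bound. The limit is controlled, so $K_\infty$ is an immersion. It is real because each $Z_j$ is symmetric.

In the Diophantine case take $Z=\emptyset$. In step $j\ge0$, shrink the body three times by $2^{-j}\delta/6$. Proposition 2.3(ii) gives $\Gamma_j=C'2^{j\sigma}\delta^{-\sigma}$ and $\tau=0$, so the errors satisfy $\epsilon_{j+1}\le C\Gamma_j^4\epsilon_j^2$.

If $\Gamma_0^4\epsilon_0$ is small enough, induction gives $\Gamma_j^4\epsilon_j\le2^{-j}\Gamma_0^4\epsilon_0$. The corrections to $(K,\lambda)$ then total at most $C\Gamma_0^2\epsilon_0$, and those to $DK$ at most $C\Gamma_0^3\epsilon_0$. We conclude as before. ∎

## 7. Necessity of the arithmetic condition

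We prove Theorem 3.5, beginning with the implications that follow from Section 6.

*Proof that (a) implies (b) and (c).* The map (1.2) is exact for $\Omega=dx\wedge dy$. Take $p=0$, $K_0=(\theta,\omega)$, $E=I$ and $N_0=\binom0I$. Then $P_0=I$ and $S=I$, so (H2) and (H3′) hold. The error is $(\nabla V,\nabla V)$.

For (b), apply Theorem 3.2 to the body $G+B_{\delta/4}$, with loss $\delta/4$ and $\rho=\delta/8$. Then replace $u$ by $u(\cdot-\langle u\rangle)-\langle u\rangle$, which is again a solution and has zero average.

For (c), note that when $p=0$ the estimates do not use the reality of $f$. Apply them to $tV$ with $t$ complex and small. Every Newton iterate is holomorphic in $t$, and the convergence is uniform. The same normalization completes the proof. ∎

### 7.1. A semi-standard model

For a unit vector $v$, let $\mathcal C=\{x:v\cdot x\ge\frac{\sqrt3}2|x|\}$ and $\mathcal C^*=\mathcal C\cap\mathbb Z^m\setminus\{0\}$. For $x,y\in\mathcal C$ we have
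$$x\cdot y\ge\tfrac12|x||y|,\qquad|x+y|\ge|x|.\tag{7.1}$$
For $0<\beta\le1$, put
$$W(x)=\sum_{\nu\in\mathcal C^*}e^{-\beta|\nu|}e^{i\nu\cdot x}.$$
The formal series $u=-i\sum_{k\in\mathcal C^*}\phi_ke^{ik\cdot\theta}$ solves (3.2) for the potential $tW$ exactly when
$$d_k^2\phi_k=t\sum_{j\ge0}\frac1{j!}\sum_{\nu+k_1+\dots+k_j=k}e^{-\beta|\nu|}\,\nu\prod_{l=1}^j(\nu\cdot\phi_{k_l}),\tag{7.2}$$
where all the indices $\nu,k_l$ lie in $\mathcal C^*$.

The sum is finite and determines $\phi_k$ recursively, as a polynomial in $t$. For $t>0$, every term lies in $\mathcal C$, and the term $j=0$ is nonzero. By (7.1), $d_k^2|\phi_k|$ is at least the norm of any single term.

We will pass through the following statement.

**(d)** *For every $v$ and $\beta$ there is $t>0$ such that $|\phi_k|\le1$ for all $k\in\mathcal C^*$.*

**Lemma 7.1.** *(b) implies (d).*

*Proof.* Take $\delta=\beta/2$, $G_s=(-s,s)v+B_{\beta/4}$, and the real analytic potentials
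$$V_s(x)=t\big(W(x+isv)+W(-x+isv)\big).$$
Then $\|V_s\|_{G_s+B_\delta}\le Ct$, uniformly in $s>0$. Fix $t$ so small that (b) applies, and let $u_s$ be the solutions.

The functions $w_s(\theta)=u_s(\theta-isv)$ have zero average and are bounded by $\beta/4$ for $\operatorname{Im}\theta\in(0,2s)v+B_{\beta/4}$. They solve (3.2) for the potential $t(W(x)+W(-x+2isv))$.

By Montel's theorem, a subsequence converges as $s\to\infty$ to a zero-average solution $w$ for the potential $tW$. It is bounded by $\beta/4$ for $\operatorname{Im}\theta\in(0,\infty)v+B_{\beta/4}$. Hence $\hat w_k=0$ whenever $v\cdot k<0$.

It follows that the $k$-th Fourier coefficient of $\nabla W(\theta+w)$ involves only those $\hat w_{k'}$ with $v\cdot k'\le v\cdot k-\frac12$. By induction on $\lfloor2v\cdot k\rfloor$, we get $\hat w_k=-i\phi_k$ on $\mathcal C^*$ and $\hat w_k=0$ elsewhere. Thus $|\phi_k|\le\beta/4$. ∎

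The next proof uses polynomial dependence on a parameter, in the manner of Il'yashenko and Pérez-Marco [PM].

**Lemma 7.2.** *(c) implies (d).*

*Proof.* Apply (c) to the real potentials $V_\varphi(x)=e^{i\varphi}W(x)+e^{-i\varphi}W(-x)$, and write the solution as $\sum_{\ell\ge1}t^\ell u_\ell(\varphi)$. At order $\ell$, equation (3.2) reads
$$(u_\ell)_+-2u_\ell+(u_\ell)_-=\sum_j\frac1{j!}\sum_{\ell_1+\dots+\ell_j=\ell-1}D^j\nabla V_\varphi\,[u_{\ell_1},\dots,u_{\ell_j}].$$
By induction, each Fourier coefficient of $u_\ell(\varphi)$ is a trigonometric polynomial in $\varphi$ of degree at most $\ell$. By interpolation, so is $u_\ell(\varphi)$ itself, with coefficients in $C^0$.

The coefficients $u_\ell^*$ of $e^{i\ell\varphi}$ obey the same recursion with $W$ in place of $V_\varphi$. So the $k$-th Fourier coefficient of $u^*_\ell$ is the coefficient of $t^\ell$ in $-i\phi_k$.

The closed sets $\{\varphi:\|u_\ell(\varphi)\|_{C^0}\le R^\ell\text{ for all }\ell\}$, $R\in\mathbb N$, cover the circle. By Baire's theorem one of them contains an arc. Lagrange interpolation at $2\ell+1$ equally spaced points of this arc gives $\|u_\ell^*\|_{C^0}\le(CR)^\ell$, with $C$ depending only on the arc. Hence $|\phi_k|\le\sum_{\ell\ge1}(CRt)^\ell\le1$ for small $t$. ∎

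### 7.2. Strong resonances are sparse

Put $R_n=\{k\in Z_n\setminus Z_{n+1}:|k|\le4^n\}$, and call $n$ *active* if $R_n\ne\emptyset$. Let $q=2m+3$.

**Lemma 7.3.** *For large $n$, the interval $[n,qn]$ contains at most $2m$ active integers.*

*Proof.* Otherwise it contains active integers $n_0<\dots<n_m$ with gaps at least $2$. Choose $k_i\in R_{n_i}$. By Cramer's rule there is a nontrivial integer relation $\sum a_ik_i=0$ with $|a_i|\le C4^{qmn}$. Let $i$ be the first index with $a_i\ne0$.

Write $[k]=\operatorname{dist}(k\cdot\omega,2\pi\mathbb Z)$, so that $d_k\le[k]\le\frac\pi2d_k$. For large $n$ we have $|a_i|[k_i]\le\pi$. Therefore
$$e^{-2^{n_i+1}}<[k_i]\le[a_ik_i]\le\sum_{l>i}|a_l|[k_l]\le C4^{qmn}e^{-2^{n_i+2}} .$$
This is false for large $n$. ∎

List the large active integers in increasing order, and sort them by their position modulo $2m$. This gives $2m$ *classes*. Any two members $n'<n$ of one class satisfy $n>qn'$.

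### 7.3. Construction of the seminorms

**Lemma 7.4.** *Suppose that $t>0$ and $|\phi_k|\le1$ for all $k\in\mathcal C^*$. For each class $\mathcal N$ there are convex, positively homogeneous functions $g_n$ on $\mathcal C$ with $0\le g_{n+1}\le g_n\le\beta|\cdot|$ and*
$$g_{n+1}(k)\le g_n(k)-2^n\qquad\text{for all large }n\in\mathcal N\text{ and all }k\in R_n\cap\mathcal C .$$

*Proof.* Put $\psi(k)=\log(1/|\phi_k|)+\beta+\log4$, which is positive. Let $X_n$ be the union of the sets $R_{n'}\cap\mathcal C$ over $n'\in\mathcal N$ with $n'<n$. Define
$$g_n(x)=\inf\Big\{\beta|x_0|+\sum_ls_l\psi(k_l)\ :\ x=x_0+\sum_ls_lk_l,\ \ x_0\in\mathcal C,\ s_l\ge0\Big\},$$
where $k_l$ runs over $X_n$. Convexity, homogeneity, monotonicity and the bounds are immediate.

Let $n\in\mathcal N$ and $k\in R_n\cap\mathcal C$. Then $k\in X_{n+1}$, so $g_{n+1}(k)\le\psi(k)$. It remains to show that $\psi(k)\le g_n(k)-2^n$.

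Take any representation $k=x_0+\sum s_lk_l$ as above, and put
$$j_l=\lfloor s_l(1-1/|k_l|)\rfloor,\qquad j=\sum_lj_l,\qquad\nu=k-\sum_lj_lk_l=x_0+\sum_l(s_l-j_l)k_l .$$
We have $s_l/|k_l|\le s_l-j_l\le s_l/|k_l|+1$. Hence $\nu\in\mathcal C^*$, and
$$\tfrac j2\le v\cdot\nu\le|\nu|\le|x_0|+\sum_ls_l+\sum_l|k_l| .$$

Keep one term of (7.2), with this $\nu$ and with each $k_l$ repeated $j_l$ times. By (7.1) and $j!\le j^j$,
$$d_k^2|\phi_k|\ \ge\ te^{-\beta|\nu|}\frac{(|\nu|/2)^j}{j!}\prod_l|\phi_{k_l}|^{j_l}\ \ge\ te^{-\beta|\nu|}\,4^{-j}\prod_l|\phi_{k_l}|^{j_l}.$$
Take logarithms, and use $d_k\le e^{-2^n}$ and $j_l\le s_l$. This gives
$$\psi(k)\le\Big(\beta|x_0|+\sum_ls_l\psi(k_l)\Big)-2^{n+1}+\beta\sum_l|k_l|+\beta+\log\frac4t .$$

All vectors of $X_n$ have norm at most $4^{n/q}$. Therefore $\sum_l|k_l|\le C4^{(m+1)n/q}=o(2^n)$. Taking the infimum over representations proves the claim for large $n$. ∎

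*Proof that (d) implies (a).* Fix $\beta$. For each $v$ and each class, take $g_n$ from Lemma 7.4 and extend it to $\mathbb R^m$ by
$$\tilde g_n(x)=\begin{cases}\max\{g_n(x)+20\beta\,v\cdot x,\ 19\beta|x|\},&x\in\mathcal C,\\ 19\beta|x|,&x\notin\mathcal C.\end{cases}$$

Where $v\cdot x\le0.9|x|$, this function equals $19\beta|x|$. In the interior of $\mathcal C$ it is a maximum of convex functions. So it is convex near every $x\neq0$. Being nonnegative and positively homogeneous, it is convex on $\mathbb R^m$.

The sequence $\tilde g_n$ decreases and is bounded by $21\beta|x|$. On the cone $v\cdot x\ge0.95|x|$ it equals $g_n+20\beta\,v\cdot x$, so there it has the same decrements as $g_n$.

Cover $\mathbb R^m$ by finitely many of these smaller cones, their number depending only on $m$. Summing over them and over the $2m$ classes, put
$$\hat h_n(x)=2^{1-n}|x|+\sum_{v,\mathcal N}\big(\tilde g_n(x)+\tilde g_n(-x)\big).$$
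These are decreasing norms, bounded by $(C_m\beta+2^{1-n})|x|$.

For large $n$ and $k\in Z_n\setminus Z_{n+1}$, we have $\hat h_n(k)-\hat h_{n+1}(k)\ge2^n$. Indeed, if $|k|>4^n$ the first term provides this decrement. Otherwise $k\in R_n$, and Lemma 7.4 provides it.

Finally, let $h_n=\sum_{j\ge0}2^{-j}\hat h_{n+j}$. Each $k\in Z_n$ lies in $Z_{n+j}\setminus Z_{n+j+1}$ for some $j\ge0$, so
$$h_n(k)-h_{n+1}(k)\ge2^{-j}2^{n+j}=2^n .$$
Thus $\limsup\mathfrak b_n\le2C_m\beta$. Since $\beta$ is arbitrary, $\omega$ is convex Bruno. This completes the proof of Theorem 3.5. ∎

## 8. Comparison between the Bruno and convex Bruno conditions

For large $t$, the function $\Psi(t)=\max_{0<|k|\le t}\log(1/d_k)$ is comparable to $\sum_{Q_n\le t}2^n$. So the usual Bruno condition $\int^\infty\Psi(t)t^{-2}dt<\infty$ is equivalent to $\sum2^n/Q_n<\infty$.

By (2.2), Bruno vectors are convex Bruno. For $m=1$ every seminorm is a multiple of $|x|$, so the upper bound in (2.2) is an equality and the two conditions coincide.

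In higher dimension, shallow caps in different directions are disjoint, and their depths do not add up. This gives the following analogue of [AC, Theorem 1.6].

**Proposition 8.1.** *For every $m\ge2$ there is a convex Bruno vector that is not Bruno.*

*Proof.* Let $m=2$ and $\omega=2\pi\alpha$, and let $\|\cdot\|$ denote the distance to $\mathbb Z$. Divide the positive integers into consecutive batches numbered $s=2,3,\dots$, where batch $s$ has $s$ elements. Put $\delta_i=\delta_{(s)}=1/(s^2\log s)$ for $i$ in batch $s$. Then
$$\sum_s\delta_{(s)}<\infty,\qquad\sum_i\delta_i=\infty .$$
We will choose primitive vectors $k_i\in\mathbb Z^2$ whose norms $q_i$ grow sufficiently fast. We require that the lines $\mathbb Rk_i$ in batch $s$ make mutual angles at least $1/s$.

*Construction.* Start with $\alpha_0$ Diophantine of exponent $3$. Given $\alpha_{i-1}$, choose $k_i$ and put $\eta_i=1/(\lceil e^{\delta_iq_i}\rceil+\sqrt2)$. Since $\sqrt2$ is badly approximable, $\|j\eta_i\|\ge c\eta_i/|j|$ for $j\ne0$, with $c$ absolute.

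One of the lines $k_i\cdot\alpha\in\eta_i+\mathbb Z$ contains a segment of length $1/q_i$ within distance $2/q_i$ of $\alpha_{i-1}$. For $k\notin\mathbb Zk_i$, the function $k\cdot\alpha$ varies by at least $q_i^{-2}$ along this segment. So the proportion of the segment on which $\|k\cdot\alpha\|<t$ is at most $6tq_i^2$. Summing over $k$, we find a point $\alpha_i$ of the segment with
$$\|k\cdot\alpha_i\|\ge c\,q_i^{-2}|k|^{-3}\qquad(k\notin\mathbb Zk_i).$$
In particular $\alpha_i$ is again Diophantine of exponent $3$.

If the $q_i$ grow fast enough, the limit $\alpha=\lim\alpha_i$ satisfies $|\alpha-\alpha_i|\le4/q_{i+1}$. Moreover, $\|k\cdot\alpha\|$ and $\|k\cdot\alpha_i\|$ agree up to a factor $2$ for $0<|k|\le q_{i+1}^{1/5}$, a range that includes $k_i$. Thus $\log(1/d_{k_i})=\delta_iq_i+O(1)$, and for $q_i^{1/5}<|k|\le q_{i+1}^{1/5}$,
$$d_k\ge c|k|^{-13}\quad(k\notin\mathbb Zk_i),\qquad d_k\ge c\eta_i/|k|\quad(k\in\mathbb Zk_i).\tag{8.1}$$

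*The vector is not Bruno.* For large $i$, the largest $n$ with $k_i\in Z_n$ satisfies $2^n/Q_n\ge\delta_i/4$. These integers $n$ are distinct, so $\sum2^n/Q_n=\infty$.

*The vector is convex Bruno.* Let $n$ be large, and let $k\in Z_n$ with $|k|\le4^n$. Then $\log(1/d_k)\ge2^n\ge\sqrt{|k|}$. By (8.1), $k\in\mathbb Zk_i$ for some $i$ such that
$$n\in I_i:=\{n:\sqrt{q_i}\le2^n\le2\delta_iq_i\}.$$
The intervals $I_i$ are disjoint and increasing. Partition the large integers into consecutive intervals $J_s$, with $J_s\supset I_i$ for all $i$ in batch $s$.

Fix $\beta>0$, and put
$$\beta_s=\beta+4\sum_{s'>s}\delta_{(s')},\qquad b_{i,n}=q_i^{-1}\sum_{n'\in I_i,\ n'\ge n}2^{n'}\le4\delta_i .$$
For $n\in J_s$ define
$$h_n(x)=2^{1-n}|x|+\max\Big\{\beta_s|x|,\ \max_{i\text{ in batch }s}(\beta_s+b_{i,n})\frac{|k_i\cdot x|}{q_i}\Big\}.$$
These norms decrease with $n$, because $\beta_{s+1}+4\delta_{(s+1)}=\beta_s$. The first term gives the decrement $2^n$ at every $k$ with $|k|>4^n$.

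Since $\delta_{(s)}=o(s^{-2})$, we have $(\beta_s+4\delta_{(s)})\cos(1/s)\le\beta_s$ for large $s$. So on $\mathbb Rk_i$ the maximum equals $(\beta_s+b_{i,n})|x|$. For $n\in I_i$ and nonzero $k\in\mathbb Zk_i$, the decrement is therefore at least $2^n|k|/q_i\ge2^n$. Hence $\limsup\mathfrak b_n\le\beta$, and $\beta$ is arbitrary.

For $m>2$, append $m-2$ further frequencies. For almost every choice, $d_k\ge c|k|^{-m-1}$ whenever $k\notin\mathbb Z^2\times\{0\}$. The same argument then applies. ∎
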